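\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{A sharp lower bound for Serre's intersection multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

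\begin{abstract}
Serre's intersection multiplicity is now known to be positive. We show that it also controls the size of the scheme-theoretic intersection. Let $P$ and $Q$ be primes of complementary dimension in any regular local ring $S$, with $S/(P+Q)$ of finite length, and let $c=\dim S/Q$. We prove that $\chi(S/P,S/Q)\geq e(P;S/Q)/e(S/P)^{c-1}$, and that this constant is optimal for all values of $c$ and $e(S/P)$. The proof combines a Cayley--Hamilton theorem in mixed characteristic with an interpolation argument over $A_{\inf}$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove the following quantitative form of Serre positivity. We write $\ell$ for length, $e(I;M)$ for the Hilbert--Samuel multiplicity of an ideal $I$ on a module $M$, and $e(M)$ for that of the maximal ideal. As usual, $\chi(M,N)=\sum_i(-1)^i\ell(\Tor_i^S(M,N))$.

\begin{theorem}\label{thm:main}
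Let $(S,\m)$ be a regular local ring of dimension $n$, of any characteristic and possibly ramified. Let $P$ and $Q$ be primes such that $P+Q$ is $\m$-primary. Suppose that $d=\dim S/P$ and $c=\dim S/Q$ are positive and that $c+d=n$. Then
\[
\frac{e(P;S/Q)}{e(S/P)^{c-1}}\ \leq\ \chi(S/P,S/Q)\ \leq\ e(P;S/Q).
\]
The second inequality is an equality if and only if $P$ is generated by a regular sequence.
\end{theorem}

The content of the theorem is the first inequality. It extends to modules (Theorem \ref{thm:modules}), and applying that version twice gives a symmetric bound.

\begin{corollary}\label{cor:main}
Under the hypotheses of Theorem \ref{thm:main},
\[
\ell\big(S/(P+Q)\big)\ \leq\ e(P+Q;S)\ \leq\ e(S/P)^{c-1}\,e(S/Q)^{d-1}\,\chi(S/P,S/Q).
\]
\end{corollary}

Both results are sharp, already in ramified rings. The lower bound of Theorem \ref{thm:main} is attained for all $c\geq1$, $d\geq2$ and every value of $e(S/P)$. The last inequality of Corollary \ref{cor:main} is attained for all $c,d\geq2$ and all values of the two multiplicities. By Lech's inequality \cite{Lech}, Theorem \ref{thm:main} also gives $\chi(S/P,S/Q)\leq c!\,e(S/Q)\,\ell(S/(P+Q))$. Thus Serre's multiplicity and the length of the intersection agree up to factors depending only on $n$, $e(S/P)$ and $e(S/Q)$. For the length itself, as opposed to $e(P+Q;S)$, we determine the best constant in Corollary \ref{cor:main} only up to a factor of $c!\,d!$; see Example \ref{ex:two}.

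Here is the background. Let $M\otimes_SN$ have finite length. Serre \cite{Serre} proved the dimension inequality $\dim M+\dim N\leq n$. When this inequality is strict, $\chi(M,N)=0$ by the vanishing theorem of Roberts \cite{Roberts} and Gillet--Soul\'e \cite{GS}. We use these two facts freely. Gabber proved that $\chi(M,N)\geq0$ \cite{Berthelot}. Positivity in complementary dimensions, due to Serre in the equicharacteristic and unramified cases, was proved in general by OpenAI \cite{OpenAI}. Other proofs were then given by Ma \cite{Ma} and Lau \cite{Lau}.

Two earlier quantitative results are close to ours. The first is the bound $\chi(M,N)\geq e(M)e(N)$ for equicharacteristic and unramified $S$ \cite{Serre,Skalit}. Unlike Theorem \ref{thm:main}, it does not grow as the two supports become more tangent. The second is the solution of the St\"uckrad--Vogel conjecture \cite{KMQSY}. When $Q$ is a complete intersection, it bounds $\ell(S/(P+Q))$ by $\chi(S/P,S/Q)$ times a constant depending on the ring $S/P$. We have not found Theorem \ref{thm:main} in the literature even in equal characteristic.

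\subsection*{Outline of the proof}
Put $R=S/P$ and $e=e(R)$. In equal characteristic, $R$ is finite of rank $e$ over a power series ring. The Cayley--Hamilton theorem then bounds the order of $P$ along an arc by the total contact of the arc with the $e$ sheets of $R$. Teissier's inequality for mixed multiplicities turns this into Theorem \ref{thm:main}.

In mixed characteristic there may be no regular subring of rank $e$. The first step, in Section \ref{sec:first}, is to prove the required Cayley--Hamilton theorem anyway. We do so by splitting $R$ into sheets over the Witt vectors of a perfect big Cohen--Macaulay algebra.

The second step, in Section \ref{sec:mixed}, replaces Teissier's inequality. We use $A_{\inf}$ to attach a normalized length to the $t$-th order thickening of $S/Q$ in $c$ fixed directions. This length is at most $\chi\cdot t^c/c!+o(t^c)$. We bound it from below on curves by the first step, and then interpolate through about $t^{c-1}$ curves. Section \ref{sec:end} contains the remaining reductions and the examples.

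\subsection*{Sources of the methods}
Reduction to the diagonal through $A_{\inf}$ is Ma's idea \cite{Ma}. We rely on the first step of his proof, which expresses $\chi$ through normalized lengths and goes back to \cite{OpenAI}. We do not use his second step. The splitting of Koszul complexes is used as in \cite{BHM,Ma}. The use of characteristic polynomials as equations for a cycle is classical; compare the Chow equations in \cite{Kollar}. Lemma \ref{lem:root} is modeled on the factorization of primitive elements by Fargues and Fontaine \cite{FF}.

\section{The lower bound: the first step}\label{sec:first}

\begin{theorem}\label{thm:CH}
Let $D$ be a Noetherian complete local domain with perfect residue field $k$. Let $x=x_1,\dots,x_r$ be a system of parameters and put $e=e(x;D)$. Then $u^e\in(x)D$ for every $u\in\m_D$.
\end{theorem}

If $D$ contains a field, then $D$ is finite of rank $e$ over $k[[x]]$. The characteristic polynomial of $u$ has its non-leading coefficients in $(x)k[[x]]$, and the theorem follows. For the other case we fix some notation.

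\begin{setting}\label{set:CH}
Suppose $D$ has mixed characteristic $(0,p)$. Put $W=W(k)$ and $\Lambda_0=W[[X_1,\dots,X_r]]$. The map $\Lambda_0\to D$, $X_i\mapsto x_i$, is finite, and its image is a hypersurface $A=\Lambda_0/(g)$. Let $\overline A$ be the normalization of $A$. Then $g(0)$ is a unit times $p^a$, where $a=e(x;A)$, and $e=a\rho$, where $\rho$ is the rank of $D$ over $A$.

Call a $k[[X]]$-algebra $\Omega$ \emph{good} if it is perfect, flat over $k[[X]]$, and local with maximal ideal $\sqrt{(X)\Omega}$. The perfection of $k[[X]]$ is an example. For good $\Omega$, the ring $W(\Omega)$ is local with maximal ideal $\sqrt{(p,X)}$. It is a $\Lambda_0$-algebra via $X_i\mapsto[X_i]$, and it is flat by \cite[Tag 0912]{Stacks}.

Let $\kappa$ be the residue field of $\Omega$ and $\epsilon\colon W(\Omega)\to W(\kappa)$ the projection. The \emph{degree} of $b\in W(\Omega)$ is the $p$-adic valuation of $\epsilon(b)$. It is preserved by maps of good algebras. The units are the elements of degree zero, and $g$ has degree $a$.
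\end{setting}

\begin{lemma}\label{lem:root}
Let $\Omega$ be good and let $g'\in W(\Omega)$ be a nonunit dividing $g$. There are a map $\Omega\to\Omega'$ of good algebras and a divisor $\xi\in W(\Omega')$ of $g'$ of degree one such that $\Lambda_0\to W(\Omega')/\xi$ factors through $\overline A$.
\end{lemma}

\begin{proof}
The ring $W(\Omega)[p^{1/p^\infty}]^{\wedge p}$ is perfectoid. By Andr\'e's flatness lemma \cite[Theorem 7.14]{BS}, it has a $p$-completely faithfully flat perfectoid extension $B_1$ in which $g'$ has compatible $p$-power roots. Then $B_1$ is flat over $\Lambda_0$ and $B_1/(p,X)\neq0$. So every divisor $\gamma$ of $g$ is a nonzerodivisor on both $B_1$ and $B_1/(X)$. Hence the Koszul homology $H_i(X;B_1/\gamma)$ vanishes for $i>0$.

Passing to the colimit, the same vanishing holds for the $A$-algebra $B_2=B_1/(g'^{1/p^\infty})$. Moreover $B_2/(X)\neq0$, since $g'\in\sqrt{(p,X)}$. The $(X)$-adic completion $B$ of $B_2$ is therefore a big Cohen--Macaulay $A$-algebra \cite[\S8.5]{BH}. As $p^a\in(X)B_2$, it is perfectoid by \cite[Proposition 2.1.11]{CS}. By \cite[Theorem G]{MS}, a perfectoid big Cohen--Macaulay algebra over a complete local domain of mixed characteristic maps to one over the absolute integral closure. So $B$ maps to a perfectoid $\overline A$-algebra $B'$ on which $x$ is a regular sequence.

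Put $\Omega_1=B'^\flat$ and write $B'=W(\Omega_1)/\xi$. The map $W(\Omega)\to B'$ lifts to a map $W(\Omega)\to W(\Omega_1)$ induced by $\Omega\to\Omega_1$, and $\xi$ divides $g'$. Since $H_i(X;B')=0$ for $i>0$, derived Nakayama gives $H_i(X;W(\Omega_1))=0$ for $i>0$. Also $\xi$ is a nonzerodivisor on $W(\Omega_1)/(X)$.

Let $\mathfrak p\supseteq(X)$ be a prime of $\Omega_1$. In $W(\Omega_1/\mathfrak p)$ the element $p$ is prime, and $\xi$ is a nonunit dividing $p^a$. Thus $p$ divides $\xi$ there. As $\mathfrak p$ is arbitrary, $\xi\in\sqrt{(p,X)}$ in $W(\Omega_1)$. Therefore $p$ is a nonzerodivisor on $W(\Omega_1)/(X)$, and $H_i(X;\Omega_1)=0$ for $i>0$. The ring $\Omega_1/(X)$ is nonzero because it surjects onto $B'/(p,x)$.

Localize $\Omega_1$ at a minimal prime over $(X)$ and complete $(X)$-adically. The result $\Omega'$ is good, flatness again following from \cite[Tag 0912]{Stacks}. In $W(\Omega')$ we have $\xi=[\xi_0]+p\cdot(\text{unit})$ with $\xi_0$ a nonunit, so $\xi$ has degree one. Finally, $W(\Omega')/\xi$ is a $B'$-algebra.
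\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CH}]
Apply Lemma \ref{lem:root} $a$ times. We get a good $\Omega$ and elements $\xi_1,\dots,\xi_a$ of degree one in $\Lambda=W(\Omega)$ whose product is a unit times $g$. We also get $\Lambda_0$-algebra maps $\overline A\to\Lambda/\xi_j$. Let $I_j$ be the kernel of $\overline A\otimes_{\Lambda_0}\Lambda\to\Lambda/\xi_j$.

Choose $0\neq h\in A$ with $A_h=\overline A_h$. After inverting $h$, the ideal $I_j$ is generated by $\xi_j$, so $I_1\cdots I_a$ becomes zero. By flatness, $h$ is a nonzerodivisor on $\overline A\otimes_{\Lambda_0}\Lambda$. Hence $I_1\cdots I_a=0$.

Let $U^\rho+b_1U^{\rho-1}+\dots+b_\rho$ be the characteristic polynomial of $u$ over $\Frac A$. Each $b_i$ lies in the maximal ideal of $\overline A$. Lift its image in $\Lambda/\xi_j$ to $b_{ij}\in\Lambda$. A power of $b_i$ lies in $(x)\overline A$, so $\epsilon(b_{ij})\in pW(\kappa)$. After changing $b_{ij}$ by a multiple of $\xi_j$, we may assume that $\epsilon(b_{ij})=0$. Put $\Phi_j(U)=U^\rho+\sum_ib_{ij}U^{\rho-i}$.

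Let $D'\subseteq\Frac D$ be the ring generated by $D$ and $\overline A$. Since $b_{ij}-b_i\in I_j$, we have $\Phi_j(u)\in I_j(D'\otimes_{\Lambda_0}\Lambda)$. So $\prod_j\Phi_j(u)$ vanishes in $D'\otimes_{\Lambda_0}\Lambda$, and hence in its subring $D\otimes_{\Lambda_0}\Lambda$. Applying $\epsilon$ gives $u^{a\rho}=0$ in $D/(x)\otimes_WW(\kappa)$. This ring is faithfully flat over $D/(x)$.
\end{proof}

The main case of the lower bound is the following.

\begin{setting}\label{set:main}
Let $S,P,Q$ be as in Theorem \ref{thm:main}, with $S$ complete and with uncountable algebraically closed residue field $k$. Put
\[
R=S/P,\qquad R'=S/Q,\qquad e=e(R),\qquad \mu=e(P;R').
\]
Choose a regular system of parameters $z=(x_1,\dots,x_d,u_1,\dots,u_c)$ of $S$ such that $(x)R$ is a reduction of $\m R$. Our goal is the inequality
\begin{equation}\label{eq:goal}
\mu\leq e^{c-1}\chi(R,R').
\end{equation}
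\end{setting}

\begin{theorem}\label{thm:equal}
Inequality \eqref{eq:goal} holds if $S$ contains a field.
\end{theorem}

\begin{proof}
Put $D=R\widehat\otimes_kR'$, and write $x',u'$ for the coordinates on the second factor. We also regard $P$ as an ideal of the second factor. By \cite{Serre}, $\chi(R,R')=e(x-x',u-u';D)$. The ring $D/(x-x')$ is finite over $R'$. The associativity formula gives a $c$-dimensional module $\Gamma$ over it such that $e(x-x',w;D)=e(w;\Gamma)$ for every system of parameters $w$. With $I=(u-u')$, we get
\[
e(I;\Gamma)=\chi(R,R'),\qquad e(P;\Gamma)=e(x;R)\,e(P;R')=e\mu.
\]

For general $y\in I$ and $f_1,\dots,f_{c-1}\in P$, the mixed multiplicity of $I,P,\dots,P$ on $\Gamma$ is
\[
e(y,f_1,\dots,f_{c-1};\Gamma)=\sum_V m_V\,e(x-x',y;R\widehat\otimes_kV).
\]
Here $V=k[[\pi]]$ runs over the normalizations of the components $R'/\mathfrak q$ of $R'/(f_1,\dots,f_{c-1})$, and $m_V=e(f_1,\dots,f_{c-1};R'_{\mathfrak q})$. The ring $R[[\pi]]/(x-x',y)$ surjects onto $V/PV$. Theorem \ref{thm:CH}, applied to $\pi$, shows that $e(x-x',y;R[[\pi]])\geq\ell(V/PV)$. So the sum is at least $e(f_1,\dots,f_c;R')\geq\mu$, where $f_c\in P$ generates every $PV$.

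The inequality of Teissier and Rees--Sharp \cite[\S17.7]{HS} bounds the $c$-th power of this mixed multiplicity by $e(I;\Gamma)\,e(P;\Gamma)^{c-1}$. Hence $\mu^c\leq\chi(R,R')(e\mu)^{c-1}$.
\end{proof}

\section{The lower bound: mixed characteristic}\label{sec:mixed}

In this section we work in Setting \ref{set:main}, with $S$ of mixed characteristic $(0,p)$. Either of $R$ and $R'$ may have characteristic $p$. We begin with the input from \cite{CLMST} and \cite{Ma}.

\begin{proposition}\label{prop:input}
There is a perfectoid $R$-algebra $R_\infty$ that is local with maximal ideal $\sqrt{\m R_\infty}$, together with an additive function $\lambda$, with values in $[0,\infty]$, on the $R_\infty$-modules killed by a power of $\m$, such that the following hold.
\begin{enumerate}
\item[(a)] $\lambda(H_i(x;R_\infty))=0$ for $i>0$.
\item[(b)] If $N$ is a finitely generated $S$-module with $\ell(N/PN)<\infty$, then the numbers $\lambda(\Tor_i^S(R_\infty,N))$ are finite and their alternating sum is $\chi(R,N)$.
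\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $p\notin P$ and $S$ is ramified. Take the perfectoidization $R^{A_\infty}_{\rm perfd}$ and the normalized length of \cite[Setting 2.1]{Ma}. The locality statement holds because $R_\infty/p$ and $R/p$ have the same perfection. Part (a) is \cite[Corollary 4.0.4 and Proposition 4.0.10]{CLMST}. Part (b) follows from \cite[Theorem 2.2]{Ma} by a prime filtration of $N$. Indeed, a prime $Q_1$ with $P+Q_1$ $\m$-primary contains a prime of dimension $c$ with the same property.

Suppose that $p\notin P$ and $S$ is unramified. Then $S_1=S[\sqrt p]$ is regular and ramified. Apply the previous case to $R_1=S_1/P_1$, where $P_1$ lies over $P$, and divide $\lambda$ by $[R_1:R]$. This works because $\chi^{S_1}(R_1,S_1\otimes_SN)=[R_1:R]\,\chi(R,N)$ by the vanishing theorem.

Suppose that $p\in P$. Choose a generically \'etale Noether normalization $A\subseteq R$ by the Cohen--Gabber theorem. Take $R_\infty=R_{\rm perf}$, with the normalized length over $A_{\rm perf}$ \cite[\S2.2]{CLMST}. Then $R_\infty$ is the increasing union of the rings $R_q=R^{1/q}\otimes_{A^{1/q}}A_{\rm perf}$, where $q$ runs over the powers of $p$. Moreover
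\[
R_{pq}/R_q=E^{1/q}\otimes_{A^{1/pq}}A_{\rm perf},\qquad E=R^{1/p}/(R\otimes_AA^{1/p}),\qquad\dim E<d.
\]
Let $G$ be a bounded complex of finite free $R$-modules with homology of finite length. By \cite{Seibert}, $\ell(H_i(G\otimes E^{1/q}))=O(q^{d-1})$. Summing a geometric series gives $\lambda(H_i(G\otimes R_\infty/R_q))=O(1/q)$. Hence
\[
\lambda(H_i(G\otimes R_\infty))=\lim_q q^{-d}\,\ell(H_i(G\otimes R^{1/q})).
\]
Now (a) holds because $\{R^{1/q}\}$ is lim Cohen--Macaulay \cite[Theorem 5.4]{BHM}. Part (b) holds because $\chi(R^{1/q},N)=q^d\chi(R,N)$.
\end{proof}

\begin{setting}\label{set:Ainf}
Put $W=W(k)$ and $T=W[[z]]$. Then $S=T/\xi$, where $\xi=p-f$ with $f\in(z)T$. Let $\Omega=R_\infty^\flat$, a local ring with residue field $\kappa$, and let $\cA=A_{\inf}(R_\infty)=W(\Omega)$.

A generator of $\ker(\cA\to R_\infty)$ maps to a unit times $p$ in $W(\kappa)$. So we can lift the images of the $z_i$ in $R_\infty$ to elements of $W(\m_\Omega)=\ker(\cA\to W(\kappa))$. As in the proof of \cite[Lemma 3.5]{Ma}, formal \'etaleness of $W[z]/p^j\to T/p^j$ extends these lifts to a map $T\to\cA$ compatible with $S\to R_\infty$. The image of $\xi$ in $W(\kappa)$ is $p$. Hence $\xi$ generates $\ker(\cA\to R_\infty)$ and is a nonzerodivisor on $\cA$. Thus $\Tor_i^T(\cA,N)=\Tor_i^S(R_\infty,N)$ for every $S$-module $N$.

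For an $\cA$-module $E$ killed by a power of $\m_T$, put $\lambda(E)=\sum_j\lambda(\xi^jE/\xi^{j+1}E)$. This is additive, by the Schreier refinement theorem. Call a finitely generated $T$-module $M$ \emph{admissible} if $(\Ann M)\cA$ contains a power of $\m_T$. For such $M$ put
\[
L_i(M)=\lambda(\Tor_i^T(\cA,M)),\qquad L(M)=L_0(M).
\]
The function $L$ is subadditive on right exact sequences. By Proposition \ref{prop:input},
\[
L(T/(\xi,x))=\chi(R,S/(x))=e.
\]
\end{setting}

We write $\sigma^{[w]}$ for the sequence of $w$-th powers of the entries of a sequence $\sigma$. Suppose a complex $C$ has homology in at most $w$ consecutive degrees, all killed by $\sigma_1,\dots,\sigma_h$. Then each $\sigma_j^w$ acts as zero on $C$ in the derived category. Consequently
\begin{equation}\label{eq:split}
H_i(C)\ \text{ is a direct summand of }\ H_{i+h}\big(\Kos(\sigma^{[w]};C)\big).
\end{equation}

\begin{lemma}\label{lem:acyclic}
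The numbers $L_i(M)$ are finite for admissible $M$. Let $T'$ be $T$ or $T[[\pi]]$. Let $\fa\subseteq T'$ be generated by a regular sequence of length $h=\dim T'-c$, and suppose that $T'/\fa$ is an admissible $T$-module. Then $L_i(T'/\fa)=0$ for $i>0$, and
\[
L(T'/\fa^t)=\binom{t+h-1}{h}L(T'/\fa).
\]
\end{lemma}

\begin{proof}
Let $\sigma=(\xi,x)$. The complex $\Kos(\sigma^{[w]};\cA)$ is an iterated extension of copies of $\Kos(x;R_\infty)$. So $\lambda$ is finite on its $H_0$ and zero on its other homology modules. Let $G$ be the minimal $T$-free resolution of $M$. By \eqref{eq:split}, for $w\gg0$ the module $\Tor_i^T(\cA,M)$ is a summand of $H_{i+d+1}(G\otimes\Kos(\sigma^{[w]};\cA))$. Thus $L_i(M)$ is finite, and it is zero when $i+d+1$ exceeds the length of $G$.

The module $T'/\fa$ is Cohen--Macaulay of dimension $c$, so its projective dimension over $T$ is $d+1$. This proves the vanishing. The last formula follows because $T'/\fa^t$ has a filtration with $\binom{t+h-1}{h}$ factors $T'/\fa$.
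\end{proof}

We next compare ideals in $\cA$ by means of valuations. For finitely generated ideals $\fa\subseteq\fb$ of a ring, say that $\fb$ is \emph{nearly integral} over $\fa$ if for each $\nu\geq1$ there is a $\rho$ such that
\[
\fb^{(\nu+1)t}\subseteq\fa^{\nu(t-\rho)}\qquad\text{for all }t\geq\rho.
\]
Below, $C$ denotes a complete algebraically closed field with a rank one valuation, and $\cO_C$ is its valuation ring.

\begin{lemma}\label{lem:valuative}
Let $\fa\subseteq\fb$ be finitely generated ideals of a ring $B$, and suppose that every maximal ideal containing $\fa$ contains $\fb$. If $\fa\cO_C=\fb\cO_C$ for every map $B\to\cO_C$ sending $\fb$ into $\m_C$, then $\fb$ is nearly integral over $\fa$.
\end{lemma}

\begin{proof}
It suffices to show that $\fb^{\nu+1}$ is integral over $\fa^\nu$. If not, there is a map to a valuation ring $V$ with $\fb^{\nu+1}V\not\subseteq\fa^\nu V$. Composing with a valuation of the residue field, we may assume that $V$ is centered on a maximal ideal of $B$. Then $\fa V\neq V$, so $\fb V=\beta V$ for a nonzero nonunit $\beta$. Also $\fa^\nu V\subseteq\beta^{\nu+1}V$. The localization of $V/\bigcap_j\beta^jV$ at $\sqrt{(\beta)}$ has rank one. Embedding it in some $\cO_C$ contradicts the hypothesis.
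\end{proof}

\begin{discussion}\label{disc:untilt}
Let $\phi\colon\cA\to\cO_C$ send $\m_T$ into $\m_C$, and put $F=C^\flat$. Then $\phi$ factors as $W(\Omega)\to W(\cO_F)\to\cO_C$. For $b\in\cA$, write $\bar b\in\cO_F$ for the image of $b$ modulo $p$, so that $b\equiv[\bar b]\pmod p$ in $W(\cO_F)$. The elements $\bar z_i$ and $\bar\xi$ are nonunits, so $\Omega\to\cO_F$ is local.

It follows that $W(\cO_F)/\xi$ is the valuation ring $\cO_{C'}$ of a second untilt $C'$ of $F$, possibly $F$ itself; see \cite{FF}. This ring is an algebra over $R_\infty=\cA/\xi$, and $\cO_C/\phi(\xi)$ is a common quotient of $\cO_C$ and $\cO_{C'}$. On both untilts we normalize the absolute value by $|[b]|=|b|_F$.
\end{discussion}

\begin{lemma}\label{lem:rank}
The module $T/(p,x)$ is admissible, $L(T/(p,x))\leq e$, and $L_i(T/(p,x))=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $\phi$ be as in Discussion \ref{disc:untilt}. Since $(x)R$ is a reduction of $\m R$, in $\cO_{C'}$ we have
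\[
r:=\max_i|x_i|=\max_i|z_i|\geq|p|.
\]
By our choice of lifts, $z_i-[\bar z_i]\in pW(\m_F)$. In $\cO_{C'}$ this difference has absolute value less than $r$, or is zero if $r=0$. Hence $\max_i|\bar x_i|=\max_i|\bar z_i|$. As $z_i\equiv[\bar z_i]\pmod p$ in $\cO_C$, we get $(p,x)\cO_C=\m_T\cO_C$.

By Lemma \ref{lem:valuative}, $\m_T\cA$ is nearly integral over $(p,x)\cA$. In particular $T/(p,x)$ is admissible. Since $(\xi,x)\subseteq\m_T$, Lemma \ref{lem:acyclic} gives the vanishing and the inequality
\[
\binom{\nu(t-\rho)+d}{d+1}L(T/(p,x))\leq\binom{(\nu+1)t+d}{d+1}\,e.
\]
Let $t\to\infty$ and then $\nu\to\infty$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Put $T'=T[[\pi]]$, $D=R[[\pi]]$ and $\cU=\cA\otimes_TT'$. Let $\fa\subseteq\fb$ be ideals of $T'$ containing $\xi$. Suppose that $\fa D$ is $\m_D$-primary and is a reduction of $\fb D$. Then $\fb\cU$ is nearly integral over $\fa\cU$.
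\end{lemma}

\begin{proof}
Since $\cU/\xi$ is a $D$-algebra, $\fa\cU$ contains a power of $\m_{T'}$. By Lemma \ref{lem:valuative}, it suffices to prove $\fa\cO_C=\fb\cO_C$ for each $\phi\colon\cU\to\cO_C$ sending $\m_{T'}$ into $\m_C$. If $\phi(\xi)=0$, then $\cO_C$ is a $D$-algebra and this is clear.

Otherwise use Discussion \ref{disc:untilt}, and choose $\pi^\flat\in\m_F$ such that $[\pi^\flat]$ maps to $\phi(\pi)$. Extend $R\to\cO_{C'}$ to $D$ by $\pi\mapsto[\pi^\flat]$. Then $\fa\cO_{C'}=\fb\cO_{C'}$. The two resulting maps from $T'$ to $\cO_C/\phi(\xi)$ agree on $T[\pi]$ and kill a power of $\pi$, so they are equal. Therefore $\fb\cO_C\subseteq\fa\cO_C+\xi\cO_C=\fa\cO_C$.
\end{proof}

We now introduce the thickenings. For an $S$-module $N$ put
\[
N^{(t)}=N[y_1,\dots,y_c]/(y)^t,\qquad N^{[s]}=N[y_1,\dots,y_c]/(y_1^s,\dots,y_c^s).
\]
We let $T$ act on these through the $W$-algebra map
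\[
T\to S[[y]],\qquad x_i\mapsto x_i,\qquad u_j\mapsto u_j+y_j.
\]
Both constructions are exact in $N$. The original action of $S$ on $N$ induces a second action, which commutes with that of $T$. Both modules have finite filtrations with factors $N$, on which the two actions agree. So they are admissible when $N$ is finitely generated and $\ell(N/PN)<\infty$.

Note that $k^{(t)}$ is a quotient of $T/(p,x)$, and that $k^{[s]}=T/(p,x,u^{[s]})$. Lemma \ref{lem:rank} thus gives, for $H$ of finite length,
\begin{equation}\label{eq:finite}
L(H^{(t)})\leq e\,\ell(H),\qquad L_j(H^{[s]})\leq\binom cj\,e\,\ell(H).
\end{equation}
In particular $L_j(H^{[s]})=0$ for $j>c$.

\begin{proposition}\label{prop:upper}
We have $\limsup_t\,c!\,L(R'^{(t)})/t^c\leq\chi(R,R')$.
\end{proposition}

\begin{proof}
Let $A\subseteq R'$ be a regular subring over which $R'$ is finite, with regular system of parameters $\sigma_1,\dots,\sigma_c$. We first recall why
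\begin{equation}\label{eq:koszul}
\ell(H_b(\sigma^{[w]};R'))=O(w^{c-1})\qquad\text{for }b\geq1.
\end{equation}
There is an exact sequence $0\to A^r\to R'\to E\to0$ with $\dim E<c$, and $H_b(\sigma^{[w]};R')$ embeds in $H_b(\sigma^{[w]};E)$. Let $\tau$ be a system of parameters of $E$. By \eqref{eq:split}, the latter module is a summand of the homology of $\Kos(\sigma^{[w]},\tau^{[w']};E)$ for some $w'=O(w)$. The total length of this homology is at most $2^c(w')^{\dim E}\sum_j\ell(H_j(\tau;E))$. This proves \eqref{eq:koszul}.

Regard $\cA\otimes^{\mathbf L}_TR'^{[s]}$ as a complex over the polynomial ring $\cA[\sigma]$, with $\sigma$ acting through the second action. The $(y)$-adic filtration of $R'^{[s]}$ has at most $cs$ steps, and $P+Q$ kills $\Tor^T_i(\cA,R')$. So the homology of this complex is killed by $\sigma^{[w]}$ for some $w=O(s)$. After multiplying $w$ by $n+2$, we may apply \eqref{eq:split}. The resulting spectral sequence, with \eqref{eq:finite} and \eqref{eq:koszul}, gives for $i>0$
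\[
L_i(R'^{[s]})\leq\sum_bL_{i+c-b}\big(H_b(\sigma^{[w]};R')^{[s]}\big)\leq2^ce\sum_{b\geq i}\ell(H_b(\sigma^{[w]};R'))=O(s^{c-1}).
\]
On the other hand, $\sum_i(-1)^iL_i(R'^{[s]})=s^c\chi(R,R')$ by Proposition \ref{prop:input}(b). Hence
\[
L(R'^{[s]})=s^c\chi(R,R')+O(s^{c-1}).
\]

Finally, put $j=\lceil t/s\rceil$. Then $R'^{(t)}$ is a quotient of $R'[y]/(y_1^s,\dots,y_c^s)^j$, which has a filtration with $\binom{j+c-1}{c}$ factors $R'^{[s]}$. The limit superior is therefore at most $L(R'^{[s]})/s^c$ for every $s$.
\end{proof}

The next proposition is where the Cayley--Hamilton theorem enters.

\begin{proposition}\label{prop:curve}
Let $K$ be a reduced one-dimensional quotient of $R'$, with normalization $\widetilde K$. Then
\[
\limsup_t\,L(K^{(t)})/t\geq\ell(\widetilde K/P\widetilde K).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:finite}, $L(K^{(t)})\geq L(\widetilde K^{(t)})-e\,\ell(\widetilde K/K)$. So it is enough to bound $L(\widetilde K^{(t)})$.

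Let $V$ be a factor of $\widetilde K$, a complete discrete valuation ring with residue field $k$. Map $T'=T[[\pi]]$ onto $V$ by sending $\pi$ to a uniformizer, and let $\fb_V$ be the kernel. Put $D=R[[\pi]]$, so that $D/\fb_VD=V/PV$. Choose $\delta_1,\dots,\delta_{d+1}\in\fb_V$ generating a reduction of $\fb_VD$. By Theorem \ref{thm:CH} we have $\pi^{e(\delta;D)}\in\fb_VD$. That is,
\[
e(\delta;D)\geq\ell(V/PV).
\]

Put $\fa=(\xi,\delta)$ and $M=T'/\fa$. Since $M/PM=D/(\delta)$ has finite length, $M$ is finite over $S$. By the dimension inequality, $\dim M\leq c$. So $\xi,\delta$ is a regular sequence, and $\Tor_i^S(R,M)=H_i(\delta;D)$. Lemma \ref{lem:acyclic} and Proposition \ref{prop:input}(b) give
\[
L(T'/\fa^t)=\binom{t+d+1}{d+2}\,e(\delta;D).
\]
By Lemma \ref{lem:transfer}, it follows that
\begin{equation}\label{eq:volume}
\liminf_t\frac{(d+2)!\,L(T'/\fb_V^t)}{t^{d+2}}\geq\ell(V/PV).
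\end{equation}

Let $\eta$ generate the kernel of $W[[\pi]]\to V$, and let $a_i\in W[[\pi]]$ lift the image of $x_i$ in $V$. The ideal $\mathfrak w=(\eta,x_1-a_1,\dots,x_d-a_d)$ lies in $\fb_V$, and $T'/(\mathfrak w+\fb_V^s)\cong V^{(s)}$ as $T$-modules. The $j$-th factor of the $\mathfrak w$-adic filtration of $T'/\fb_V^t$ is a quotient of $\binom{j+d}{d}$ copies of $V^{(t-j)}$. Summing over $V$, we obtain
\[
\sum_VL(T'/\fb_V^t)\leq\sum_{j=0}^{t-1}\binom{j+d}{d}L(\widetilde K^{(t-j)}).
\]
Suppose $L(\widetilde K^{(s)})\leq\alpha s$ for all large $s$. Then the right side is at most $\alpha\,t^{d+2}/(d+2)!+O(t^{d+1})$. Now \eqref{eq:volume} forces $\alpha\geq\ell(\widetilde K/P\widetilde K)$.
\end{proof}

We also need a supply of such curves.

\begin{lemma}\label{lem:bertini}
There are a reduction $J=(f_1,\dots,f_c)$ of $PR'$ and a dense open set $U\subseteq k^{c-1}$ with the following property. For $\theta\in U$, the curve $R'/(f_i-[\theta_i]f_c:i<c)$ is generically reduced. Its reduced quotient $K_\theta$ satisfies
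\[
\ell(K_\theta/f_cK_\theta)=\ell(\widetilde K_\theta/P\widetilde K_\theta)=\mu.
\]
\end{lemma}

\begin{proof}
Choose a reduction $J=(f_1,\dots,f_c)$. The map $W[[X_1,\dots,X_c]]\to R'$, $X_i\mapsto f_i$, is finite, with principal kernel $(g)$. We may assume that $R'$ is generically \'etale over the image. This is automatic if $p\neq0$ in $R'$. Otherwise, choose $w_1,\dots,w_c\in\m R'$ whose differentials form a basis of the differentials of $\Frac R'$, and choose $0\neq b\in J$. Replacing $f_i$ by $f_i+\alpha b^pw_i$ for general $\alpha\in k$ preserves $J$ and makes the $df_i$ a basis.

Write $h_\theta\in W[[X_c]]$ for the result of substituting $X_i=[\theta_i]X_c$, $i<c$, in a power series $h$. If $h\notin(g)$, then $g_\theta$ and $h_\theta$ are coprime for general $\theta$. Indeed, $W[[X]]/(g,h)$ has dimension at most $c-1$, so $c-1$ general linear forms in $X$ generate a reduction of $(X)$ there. Applying this to an element $h$ whose inversion makes $R'$ \'etale, we are reduced to showing that $g_\theta$ is squarefree for general $\theta$.

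This is clear if $g=p$. Otherwise $g(0)\neq0$, and for general $\theta$ the nonunit $g_\theta$ is coprime to $pX_c$. Put $h=\sum_iX_i\,\partial g/\partial X_i$, so that $h_\theta=X_c\,dg_\theta/dX_c$. In characteristic zero, differentiation lowers the multiplicity of each irreducible factor of $g_\theta$ by exactly one. So $g_\theta$ does not divide $h_\theta$, and $h\notin(g)$. Then $g_\theta$ is coprime to its derivative for general $\theta$, as required.

The associativity formula now gives $\ell(K_\theta/f_cK_\theta)=e(J;R')=\mu$. Also $P\widetilde K_\theta=f_c\widetilde K_\theta$, since $J$ is a reduction of $PR'$.
\end{proof}

\begin{theorem}\label{thm:mixed}
Inequality \eqref{eq:goal} holds if $S$ has mixed characteristic.
\end{theorem}

\begin{proof}
If $c=1$, take $K=R'$ in Proposition \ref{prop:curve} and compare with Proposition \ref{prop:upper}. So assume $c\geq2$. Fix $0<\varepsilon<1$, and use the notation of Lemma \ref{lem:bertini}. By Proposition \ref{prop:curve}, every $\theta\in U$ lies in
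\[
\Theta(t)=\{\theta\in U: L(K_\theta^{(t)})\geq(1-\varepsilon)\mu t\}
\]
for infinitely many $t$. As $k$ is uncountable, $U$ is not a countable union of subsets that are not Zariski dense. So $\Theta(t)$ is Zariski dense for infinitely many $t$. Fix such a $t$.

By density, we can choose inductively finite sets $\Theta_0\subseteq\Theta_1\subseteq\cdots\subseteq\Theta(t)$ such that evaluation identifies the polynomials of degree at most $j$ with the functions on $\Theta_j$. With $\Theta_{-1}=\emptyset$, the set $\Theta_j\setminus\Theta_{j-1}$ has $\binom{j+c-2}{c-2}$ elements.

Put $\cN=\cA\otimes_TR'^{(t)}$, with its second action of $R'$. The ideal $J$ acts nilpotently on $\cN$. Put
\[
\cN_\theta=\cN\otimes_{R'}K_\theta=\cA\otimes_TK_\theta^{(t)}.
\]
The evaluation matrix of $\Theta_j$ is invertible over $k$, so that of the Teichm\"uller lifts is invertible over $W$. Hence, for each $\theta\in\Theta_j$, some element of $J^j$ maps to $f_c^j$ in $K_\theta$ and to zero in $K_{\theta'}$ for all other $\theta'\in\Theta_j$. Therefore the $\cA$-linear map
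\[
J^j\cN/J^{j+1}\cN\longrightarrow\bigoplus_{\theta\in\Theta_j}f_c^j\cN_\theta/f_c^{j+1}\cN_\theta
\]
is surjective. Summing over $j$ gives
\[
L(R'^{(t)})\geq\sum_{j\geq0}\ \sum_{\theta\in\Theta_j\setminus\Theta_{j-1}}\lambda(f_c^j\cN_\theta).
\]
By \eqref{eq:finite} we have $\lambda(\cN_\theta/f_c^j\cN_\theta)\leq e\,\ell(K_\theta/f_c^jK_\theta)=ej\mu$. Thus
\[
L(R'^{(t)})\geq\mu\sum_{j\geq0}\binom{j+c-2}{c-2}\max\{(1-\varepsilon)t-ej,\,0\}=\frac{\mu(1-\varepsilon)^c\,t^c}{c!\,e^{c-1}}+O(t^{c-1}).
\]
This holds for infinitely many $t$. Proposition \ref{prop:upper} now gives $(1-\varepsilon)^c\mu\leq e^{c-1}\chi(R,R')$. Let $\varepsilon\to0$.
\end{proof}

\section{Completion of the proof and sharpness}\label{sec:end}

A module is called \emph{unmixed} if all of its associated primes have the same dimension.

\begin{theorem}\label{thm:modules}
Let $S$ be a regular local ring of dimension $n$. Let $M$ and $N$ be nonzero finitely generated modules such that $M\otimes_SN$ has finite length and $\dim M+\dim N=n$. Suppose that $M$ is unmixed and that $c=\dim N\geq1$. Then
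\[
e(\Ann M;N)\leq e(M)^{c-1}\,\chi(M,N).
\]
\end{theorem}

\begin{proof}
Choose a flat local extension $S\to S'$ with $\m S'=\m_{S'}$, where $S'$ is complete with uncountable algebraically closed residue field. Then $S'$ is regular, and all the numbers in the statement are preserved. The fibers of $S\to S'$ are Cohen--Macaulay, so $M\otimes_SS'$ is unmixed. We may therefore assume $S=S'$. By additivity and the vanishing theorem, we may also assume that $N=S/Q$ with $Q$ prime.

Let $P_i$ be the associated primes of $M$. Put $m_i=\ell(M_{P_i})$, $e_i=e(S/P_i)$ and $\chi_i=\chi(S/P_i,N)$. By Theorems \ref{thm:equal} and \ref{thm:mixed},
\[
e(P_i;N)\leq e_i^{c-1}\chi_i.
\]
(This is trivial if $P_i=\m$.) Since $M$ embeds in $\bigoplus_iM_{P_i}$, we have $\prod_iP_i^{m_i}\subseteq\Ann M$. Minkowski's inequality for multiplicities \cite[\S17.7]{HS} and H\"older's inequality give
\[
e(\Ann M;N)^{1/c}\leq\sum_im_i\,e_i^{(c-1)/c}\chi_i^{1/c}\leq\Big(\sum_im_ie_i\Big)^{(c-1)/c}\Big(\sum_im_i\chi_i\Big)^{1/c}.
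\]
The last two sums are $e(M)$ and $\chi(M,N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
The lower bound is Theorem \ref{thm:modules}. For the rest, pass to $S[t]_{\m[t]}$ so that the residue field is infinite. Choose $f_1,\dots,f_c\in P$ generating a reduction of $P$ on $S/Q$, and put $B=S/(f)$. By the dimension inequality, $f$ is a regular sequence. Hence
\[
\chi(B,S/Q)=e(f;S/Q)=e(P;S/Q).
\]
The prime $P$ is minimal over $(f)$, and every minimal prime of $(f)$ contributes positively to $\chi(B,S/Q)$. This proves the upper bound. Since $(f)$ is unmixed, equality forces $P=(f)$. Conversely, if $P$ is generated by a regular sequence, we may take that sequence for $f$.

Now choose $g_1,\dots,g_d\in Q$ generating a reduction of $Q$ on $B$. Since $S$ is Cohen--Macaulay,
\[
\ell(S/(P+Q))\leq e(P+Q;S)\leq\ell(S/(f,g))=e(Q;B).
\]
Theorem \ref{thm:modules}, applied to the pair $(S/Q,B)$ and then to the pair $(S/P,S/Q)$, gives
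\[
e(Q;B)\leq e(S/Q)^{d-1}e(P;S/Q)\leq e(S/Q)^{d-1}e(S/P)^{c-1}\chi(S/P,S/Q).\qedhere
\]
\end{proof}

\begin{example}\label{ex:one}
The lower bound of Theorem \ref{thm:main} is an equality whenever $S/P$ is regular. To treat multiplicity $e\geq2$, let $A$ be a complete regular local ring of dimension $d\geq2$, for instance a ramified one. Let $x_1,\dots,x_d$ be a regular system of parameters. Let $\tau^e=x_1$, and put
\[
g_i=x_1^{e^i}x_2^{e^c-e^i}\quad(1\leq i\leq c),\qquad\mathfrak g=(g_1,\dots,g_c),\qquad R=A[\tau g_1,\dots,\tau g_c]=\bigoplus_{j<e}\tau^j\mathfrak g^j.
\]
Let $S=A[[u_1,\dots,u_c]]$ and $Q=\m_AS$. Let $P$ be the kernel of $S\to R$, $u_i\mapsto\tau g_i$.

Since $(\tau g_i)^e\in\m_A^{e+1}$, the ideal $\m_AR$ is a reduction of $\m_R$. So $e(R)$ and $\chi(S/P,S/Q)$ both equal the rank $e$ of $R$ over $A$. For $j<e$, the monomials of degree $j$ in the $g_i$ are distinct monomials of one degree in $x_1,x_2$, by uniqueness of expansions in base $e$. They therefore generate $\mathfrak g^j$ minimally, and $P+Q=(u)^e+Q$. Thus
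\[
e(P;S/Q)=e^c=e(S/P)^{c-1}\chi(S/P,S/Q).
\]
\end{example}

\begin{example}\label{ex:two}
Let $c,d\geq2$ and $e,e'\geq1$, and let $k$ be a perfect field of characteristic $p$. Define a prime $P_0\subseteq k[[x,u]]$ as in Example \ref{ex:one}, with $A=k[[x]]$ and with each $g_i$ replaced by $g_i^{e'}$. (For $e=1$ take $P_0=(u)$.) Define $Q_0$ in the same way, exchanging $(x,e)$ with $(u,e')$.

For $|\alpha|=j<e$, the new monomials $g^\alpha$ are distinct monomials of one degree in $x_1^{e'},x_2^{e'}$. So their products with monomials in $x$ of degree less than $e'$ are all distinct. It follows that $P_0\subseteq(u)^e+(x)^{e'}$, and the same holds for $Q_0$.

Lift a nonzero element of $P_0Q_0$ to $f\in((u)^e+(x)^{e'})^2\subseteq W(k)[[x,u]]$. Then $S=W(k)[[x,u]]/(p-f)$ is a ramified regular local ring. The preimages $P,Q\subseteq S$ of $P_0,Q_0$ satisfy $P+Q\subseteq(u)^e+(x)^{e'}$. The tangent cones of $S/P$ and $S/Q$ are supported on $\{u=0\}$ and $\{x=0\}$. By Tennison's theorem \cite{Tennison}, $\chi(S/P,S/Q)=e(S/P)\,e(S/Q)=ee'$. On the other hand,
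\[
e(P+Q;S)\geq e^c(e')^d,\qquad\ell(S/(P+Q))\geq\binom{e+c-1}{c}\binom{e'+d-1}{d}\geq\frac{e^c(e')^d}{c!\,d!}.
\]
So the last inequality of Corollary \ref{cor:main} is an equality. Moreover, the resulting bound for the length cannot be improved by more than a factor of $c!\,d!$.
\end{example}

\end{document}
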